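\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ml}{\mathcal}
\newcommand{\ch}{\mathrm{CH}}
\newcommand{\Gr}{\mathrm{Griff}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}
\title{One-cycles on abelian threefolds\\ and $K_3$ of the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare a piece of the motivic homology of an abelian threefold with the same piece for a torus to which it degenerates. This gives a map from the Griffiths group of the threefold to $K_3(\Qb)\otimes\Q$, and we prove that the map is surjective. The theorem applies to the generic principally polarized abelian threefold and to the cube of the generic elliptic curve. It follows that their Griffiths groups are not spanned by Ceresa cycles of isogenous Jacobians, and are not finitely generated even under Hecke correspondences.
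\end{abstract}

\noindent Mathematics Subject Classification (2020): 14C25, 19E15, 14K15

\noindent Keywords: abelian threefold, Griffiths group, Bloch group, Mumford curve

\section{Introduction}

Let $G$ be a three-dimensional semiabelian variety over a field $\kappa$ of characteristic zero. Sugiyama \cite{Sug}, using \cite{AEH}, extended Beauville's decomposition \cite{Be} to the motivic homology of semiabelian varieties. We consider the summand $H_2(G,\Q(1))_{(3)}$, on which multiplication by $n$ acts as $n^3$. For an abelian threefold $A$ and for the split torus it is
\begin{align}\label{ends}
H_2(A,\Q(1))_{(3)}\simeq \ch^2(A;\Q)^{(3)},\qquad
H_2(\Gm^3,\Q(1))_{(3)}\simeq K_3^{\rm ind}(\kappa)\otimes\Q .
\end{align}
The first group consists of homologically trivial one-cycles. It therefore maps to the Griffiths group $\Gr(A)$ of such cycles modulo algebraic equivalence, taken here with $\Q$-coefficients. Two classical theorems say that the groups \eqref{ends} are large.

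\begin{thm}[Ceresa \cite{Ce}, Nori \cite{No}]\label{nori}
Let $A$ be a very general principally polarized complex abelian threefold. The Ceresa cycles $C-(-1)_*C$ of the Jacobians isogenous to $A$ span an infinite-dimensional subspace of $\Gr(A)$.
\end{thm}

\begin{thm}[Borel \cite{Bo}, Bloch \cite{Bl}, Suslin \cite{Su}]\label{borel}
Let $E$ be a number field. Then $K_3(E)\otimes\Q$ is the Bloch group $B(E)$ (cf.\ Notation). The Bloch--Wigner dilogarithm, taken at all embeddings $\sigma:E\to\C$, gives an isomorphism
\[
B(E)\otimes\R\simeq\{(y_\sigma)\in\textstyle\prod_\sigma\R\ |\ y_{\bar\sigma}=-y_\sigma\}.
\]
\end{thm}

We show that $K_3$ of all number fields together is a quotient of the Griffiths group in Theorem \ref{nori}.

Put $k=\Qb$ and let $K=\bigcup_n k((q^{1/n}))$ be the field of Puiseux series. Let $b=(b_{ij})$ be a positive definite symmetric integral $3\times3$ matrix, and let $Q=(Q_{ij})$ be a symmetric matrix with
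\begin{align}\label{per}
Q_{ij}\in q^{b_{ij}}\bigl(1+q\,k[[q]]\bigr).
\end{align}
The quotient of $\Gm^3$ by the group generated by the columns of $Q$ is a principally polarized abelian threefold $A_Q$ over $k((q))$ \cite{Mu2}. For $Q_{ij}=q^{\delta_{ij}}$ it is the cube of the Tate curve. For suitable $Q$ it is the generic principally polarized abelian threefold (Lemma \ref{generic}).

\begin{thm}[Proposition \ref{sp}, Theorem \ref{main}]\label{mth}
For every $Q$ as in \eqref{per}, specialization defines a \emph{surjective} homomorphism
\[
\rho:\Gr(A_{Q,K})\longrightarrow K_3(\Qb)\otimes\Q .
\]
It is already surjective on the image of $\ch^2(A_{Q,K};\Q)^{(3)}$. If $Q$ has entries in $\Q((q))$, then $\rho$ commutes with $\Gal(\Qb/\Q)$, acting on $K$ through the coefficients.
\end{thm}

Nori's cycles are the Hecke translates of one cycle, so it is natural to ask whether they span the Griffiths group. The Galois action in Theorem \ref{mth} shows that they do not, and that no finite set of cycles would suffice.

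\begin{cor}[Corollary \ref{hecke}]\label{mcor}
Let $A$ be the geometric generic principally polarized abelian threefold in characteristic zero, or the cube of the geometric generic elliptic curve. Each of the following subspaces has infinite codimension in $\Gr(A)$:
\begin{enumerate}[{\rm (1)}]
\item the span of the Ceresa cycles of all Jacobians isogenous to $A$;
\item the span of all Hecke translates of any finite set of classes.
\end{enumerate}
\end{cor}

\begin{rmk}
(a) It is known that limits of cycles can be higher $K$-classes, with dilogarithms as their Abel--Jacobi invariants. See Collino \cite{Co}, Green--Griffiths--Kerr \cite{GGK} and del Angel et al.\ \cite{dA}. These papers start from a family of cycles and study its limit, and our $\rho$ is an algebraic version of that idea. The new assertion is the converse: every class is a limit, and one fixed abelian threefold suffices.

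(b) An oriented hyperbolic $3$-manifold of finite volume has a class in $B(\Qb)$ whose dilogarithm is its volume \cite{NY}. By Theorem \ref{mth}, each such class is the specialization of a one-cycle on the cube of the Tate curve.

(c) Beauville's vanishing conjecture, discussed in \cite{Sug}, is not settled here. We also do not determine the kernel of $\rho$, or treat degenerations of toric rank one or two. The restriction to $k=\Qb$ comes from our use of Theorem \ref{borel}.
\end{rmk}

The proof of surjectivity rests on a dimension count. A curve of genus $g$ has $3g-3$ moduli, and the existence of a map of given topological type to $A_Q$ is expressed by $3g-3$ equations. Hence an \emph{isolated} solution at $q=0$ lifts. We first represent a given element of $B(k)$ by a solution at $q=0$, which is a network of rational curves in $\Gm^3$ (Proposition \ref{exist}). In general this network moves. The main step (Proposition \ref{rigid}) attaches further curves to it. They carry no $K_3$-class, and each attachment lowers the dimension of the tangent space, so the network eventually becomes isolated.

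Degenerations of this kind are standard in tropical geometry \cite{NS}. Changing the deformation theory of a curve by attaching other curves is a familiar device \cite{GHS}. The duality that makes it work here is a toric form of the symmetry between deformations and obstructions on a Calabi--Yau threefold \cite{Th}.

\medskip
Here is the plan of the paper. Section 2 recalls Bolbachan's reciprocity maps and uses them to construct $\rho$. Section 3 proves surjectivity. Section 4 deduces Corollary \ref{mcor}. Appendix A contains the duality lemma, and Appendix B the facts we need on periods of Mumford curves.

\subsection*{Notation}
\begin{enumerate}
\item For a field $\kappa$, we write $\bigwedge^n\kappa^\times$ for the exterior power of $\kappa^\times\otimes\Q$. A discrete valuation $\nu$ has a residue map $\partial_\nu$. It kills wedges of units, and sends $t\wedge y_2\wedge\dots\wedge y_n$ to $\bar y_2\wedge\dots\wedge\bar y_n$ if $t$ is a uniformizer and the $y_i$ are units.
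\item $\ml P(\kappa)$ is the $\Q$-vector space on symbols $[z]$, $z\in\kappa\setminus\{0,1\}$, modulo the five-term relations. One has $[1-z]=-[z]$. The Bloch group $B(\kappa)\simeq K_3^{\rm ind}(\kappa)\otimes\Q$ is the kernel of
\[
\delta:\ml P(\kappa)\to{\textstyle\bigwedge^2}\kappa^\times,\qquad [z]\mapsto z\wedge(1-z).
\]
The Bloch--Wigner function $D:\ml P(\C)\to\R$ satisfies $dD(z)=\pm r_1(z\wedge(1-z))$, where $r_1(f\wedge g)=\log|f|\,d\arg g-\log|g|\,d\arg f$. By Theorem \ref{borel}, an element of $B(k)$ is determined by its dilogarithms at all embeddings $k\to\C$.
\item $R_n=k[[q^{1/n}]]$, and $K_n$ is its fraction field. We fix $Q$ and write $A=A_Q$ in Sections 2 and 3.
\item $T=\Gm^3$, and $N=\Z^3$ is its cocharacter lattice, with basis $e_1,e_2,e_3$. For $0\ne u\in N$, the image of $t\mapsto t^u$ is $T_u\subset T$. For a rational map $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ to $T$, put ${\wedge}\varphi=\varphi_1\wedge\varphi_2\wedge\varphi_3$. If $\varphi=p\,t^u$, with $t$ a uniformizer and $p$ a triple of units, then
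\begin{align}\label{res}
\partial({\wedge}\varphi)=u_1\,\bar p_2\wedge\bar p_3+u_2\,\bar p_3\wedge\bar p_1+u_3\,\bar p_1\wedge\bar p_2 .
\end{align}
\end{enumerate}

\section{The specialization map}

\subsection{Reciprocity maps}

Goncharov \cite{Go} attaches to $\alpha\in\bigwedge^3\C(W)^\times$, for a smooth complex variety $W$, a real $2$-form $r_2(\alpha)$ with logarithmic singularities. As a current it satisfies
\begin{align}\label{stokes}
dr_2(\alpha)=c_1\,\mathrm{Re}(d\log\alpha)+c_2\sum_\Delta r_1(\partial_\Delta\alpha)\,\delta_\Delta ,
\end{align}
where $\Delta$ runs over the prime divisors of $W$ and $c_1,c_2$ are universal constants. He conjectured an algebraic refinement of the integral of $r_2$ over a curve. After work of Rudenko \cite{Ru}, it was established in the following form.

\begin{thm}[Bolbachan \cite{Bol}]\label{rec}
Let $\kappa$ be algebraically closed of characteristic zero. For the smooth projective connected curves $C$ over $\kappa$ there are linear maps $H=H_C:\bigwedge^3\kappa(C)^\times\to\ml P(\kappa)$ with the following properties.
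\begin{enumerate}[{\rm (a)}]
\item $\delta H(\alpha)=\pm\sum_{x\in C}\partial_x\alpha$, with a universal sign.
\item $H(c\wedge f\wedge g)=0$ for $c\in\kappa^\times$, and $H_{\PP^1}\bigl(t\wedge(1-t)\wedge(1-z/t)\bigr)=[z]$.
\item $H_{C'}(\pi^*\alpha)=\deg(\pi)H_C(\alpha)$ for a finite map $\pi:C'\to C$.
\item For a surface $W$ over $\kappa$ and $\omega\in\bigwedge^4\kappa(W)^\times$, one has $\sum_\nu H(\partial_\nu\omega)=0$. The sum is over the divisorial valuations of $\kappa(W)$, and almost all its terms vanish.
\item For $\kappa=\C$, the number $D(H(\alpha))$ is a universal constant times $\int_{C(\C)}r_2(\alpha)$.
\end{enumerate}
\end{thm}

\begin{rmk}\label{snc}
Suppose in (d) that $W$ is smooth and projective, and that the entries of $\omega$ are units outside a simple normal crossings divisor. Then only the components of that divisor contribute. Indeed, at a closed point $\omega$ is a sum of wedges with at least two unit entries. Its residue at a valuation centered there is killed by (b).
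\end{rmk}

\begin{lem}\label{funct}
The maps $H$ commute with embeddings of algebraically closed fields.
\end{lem}

\begin{proof}
On $\PP^1$ the map $H$ is determined by (b), after affine changes of coordinate. In general write $\kappa(C)=\kappa(s)[t]/(P)$, and represent $f_1,f_2,f_3$ by polynomials in $t$ of degree less than $\deg P$. Apply (d) and Remark \ref{snc} to $P\wedge f_1\wedge f_2\wedge f_3$ on a blow-up of $\PP^1\times\PP^1$. This expresses $H_C(f_1\wedge f_2\wedge f_3)$ through values of $H$ on rational curves and on curves defined by polynomials of smaller degree. We conclude by induction.
\end{proof}

\subsection{Construction of $\boldsymbol\rho$}

Let $L$ be a complete valued extension of $K_n$ with the same value group and with residue field $\kappa$. Then $A(L)$ is the quotient of $T(L)$ by the columns of $Q$. The leading coefficient map $L^\times\to\kappa^\times$, which reduces $yq^{-v(y)}$, kills the entries of $Q$ by \eqref{per}. It therefore induces a homomorphism
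\begin{align}\label{red}
A(L)\longrightarrow T(\kappa).
\end{align}

Let $\ml W$ be a regular, projective, strictly semistable $R_n$-scheme, and let $f$ be a morphism from its generic fiber to $A$. For each component $W_a$ of the special fiber, \eqref{red} gives a rational map $\bar f_a:W_a\dashrightarrow T$.

\begin{lem}\label{local}
Zariski locally on the formal completion of $\ml W$, the map $f$ lifts to a map to $T$ of the form $p\prod_at_a^{m_a}$. Here $p$ is a triple of units, $m_a\in N$, and the $t_a$ are local equations of the $W_a$ with $\prod t_a=q^{1/n}$. In particular $\bar f_a$ is regular away from the other components. Along a component $\Delta$ of $W_a\cap W_{a'}$ one has
\[
\partial_\Delta({\wedge}\bar f_a)+\partial_\Delta({\wedge}\bar f_{a'})=0 .
\]
\end{lem}

\begin{proof}
Take a small affine open subset of the special fiber whose dual complex is a simplex. Its tube is contractible \cite[Theorem 5.2]{Ber}. Since $T^{\rm an}\to A^{\rm an}$ is a topological covering, $f$ lifts to three invertible functions on the tube. The formal coordinate ring is regular, so each of them is a unit times a monomial in the $t_a$.

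At the generic point of $\Delta$ we get $\bar f_a=p\,t_{a'}^{\,u}$ and $\bar f_{a'}=p\,t_a^{-u}$, with $u=m_{a'}-m_a$. Now use \eqref{res}.
\end{proof}

\begin{df}
Let $C$ be a smooth projective curve over $K$ and $f:C\to A_K$ a morphism. Consider the extensions $v$ of the valuation of $K$ to $K(C)$ whose residue field is the function field of a curve $C_v$ over $k$. Each gives a map $\bar f_v:C_v\dashrightarrow T$ by \eqref{red}. We put
\[
\rho(C,f)=\sum_vH({\wedge}\bar f_v)\in\ml P(k).
\]
\end{df}

Fix any semistable model of $C$. Only its components contribute to this sum. Indeed, any other $v$ lies in an open disc or an open annulus. There $f$ lifts to invertible functions, so $\bar f_v=p\,t^u$ with $p$ constant, and Theorem \ref{rec}\,(b) applies.

By Lemma \ref{local} and Theorem \ref{rec}\,(a), $\rho(C,f)$ lies in $B(k)$. For a finite map $\pi:C'\to C$, the residue degrees above each $v$ add up to $\deg\pi$, since the value group is $\Q$ and the residue characteristic is zero. Thus $\rho(C',f\pi)=\deg(\pi)\rho(C,f)$ by Theorem \ref{rec}\,(c). Hence there is a homomorphism $\rho$ from one-cycles on $A_K$ to $B(k)$ such that $\rho(f_*[C])=\rho(C,f)$.

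\begin{prop}\label{sp}
The map $\rho$ vanishes on algebraically trivial cycles, and on $\ch^2(A_K;\Q)^{(i)}$ for $i\neq3$. It commutes with $\Gal(\Qb/\Q)$ if $Q$ has entries in $\Q((q))$.
\end{prop}

\begin{proof}
\emph{Rational equivalence.} Let $W$ be a smooth projective surface over $K$, let $f:W\to A_K$ be a morphism, and let $g\in K(W)^\times$. Write $\mathrm{div}(g)=\sum n_jC_j$. After blowing up $W$, semistable reduction \cite{KKMS} gives a model $\ml W$ as in Lemma \ref{local} on which the special fiber and the closures $\ml C_j$ of the $C_j$ form a simple normal crossings divisor.

Let $\bar g_a\in k(W_a)^\times$ be the leading coefficient of $g$. Apply Theorem \ref{rec}\,(d) and Remark \ref{snc} to $\bar g_a\wedge({\wedge}\bar f_a)$, and sum over $a$. At the generic point of a double curve, $g$ is also a unit times a monomial. So the two contributions of each double curve cancel, as in Lemma \ref{local}. The remaining terms come from the components of the special fibers of the $\ml C_j$. They give $\sum n_j\rho(C_j,f)=0$.

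\emph{Algebraic equivalence.} Let $W$ and $f$ be as before, and let $\pi:W\to X$ be a surjection onto a smooth projective curve. By the first step, $\phi(x)=\rho(f_*\pi^*[x])$ defines a homomorphism on $\mathrm{Pic}(X)$. We must show that it kills $\mathrm{Pic}^0(X)$.

Extend $\pi$ to $\ml W\to\ml X$, with $\ml X$ semistable and $\ml W$ as in Lemma \ref{local}. In each component of the special fiber of $\ml X$, choose a dense open subset $U$ of the smooth locus over which all closed strata of the special fiber of $\ml W$ are smooth. If $x\in X(K)$ reduces to $\bar x\in U$, the fiber of $\ml W$ over the section $x$ is a semistable model of $\pi^{-1}(x)$. The lifts in Lemma \ref{local} restrict to it, so
\[
\phi(x)=\sum_aH\bigl({\wedge}\bar f_a|_{W_{a,\bar x}}\bigr).
\]
Fix an embedding $k\to\C$. By Theorem \ref{rec}\,(e) and Lemma \ref{funct}, $D(\phi(x))$ is a constant times the value at $\bar x$ of the continuous function $\sum_a\pi_*r_2({\wedge}\bar f_a)$ on $U(\C)$. This function has differential zero by \eqref{stokes}: holomorphic $3$-forms vanish on a surface, and the residues cancel by Lemma \ref{local}. By Theorem \ref{borel}, $\phi$ is therefore constant on the points reducing into $U$.

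The component group of a N\'eron model is finite. So a multiple of any element of $\mathrm{Pic}^0(X)$ extends, after enlarging $n$, to a line bundle on $\ml X$ of degree zero on every component \cite[\S9.7]{BLR}. Choose a rational section of this bundle that generates it at the generic points of the special fiber, and at the finitely many points of the special fiber outside the sets $U$. All points of its divisor reduce into the sets $U$, with total degree zero for each $U$. Thus $\phi$ kills this divisor.

\emph{The remaining assertions.} Composing $f$ with multiplication by $m$ multiplies ${\wedge}\bar f_v$ by $m^3$. Push-forward by $m$ acts on $\ch^2(A_K;\Q)^{(i)}$ as $m^{6-i}$, so $\rho$ kills this space unless $i=3$. Equivariance follows from Lemma \ref{funct}.
\end{proof}

\section{Main result}

\begin{thm}\label{main}
The $\Q$-vector space $B(k)$ is spanned by the elements $\rho(C,f)$, where $C$ is a Mumford curve over $K$ and $f:C\to A_K$ is a morphism.
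\end{thm}

Theorem \ref{mth} follows from this and Proposition \ref{sp}, on projecting $f_*[C]$ to $\ch^2(A_K;\Q)^{(3)}$.

\subsection{Networks}

\begin{df}
(1) A \emph{vertex} is a morphism $\varphi:\PP^1\setminus\Sigma\to T$ over $k$, where $|\Sigma|$ is $3$ or $4$, subject to the following condition. At $x\in\Sigma$, write the leading term of $\varphi$ as $p_x\,t_x^{u_x}$, with $t_x$ a local parameter, $p_x\in T(k)$ and $u_x\in N$. We require that the $u_x$ span a subgroup of rank $|\Sigma|-1$. As $\sum u_x=0$, any $|\Sigma|-1$ of them are then independent.

(2) The \emph{leg} of $\varphi$ at $x$ is the pair $(u_x,\ell_x)$, where $\ell_x$ is the class of $p_x$ in $T/T_{u_x}$. It does not depend on $t_x$.

(3) A \emph{network} is a finite set of vertices $\varphi_v$ with a pairing $h\leftrightarrow\bar h$ of all their legs, such that $u_{\bar h}=-u_h$, the ratio $\ell_h/\ell_{\bar h}$ is torsion, and the resulting graph is connected. It is \emph{exact} if all these ratios equal $1$. Its \emph{class} is $\sum_vH({\wedge}\varphi_v)$.
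\end{df}

The class of a network lies in $B(k)$, by \eqref{res} and Theorem \ref{rec}\,(a). By Theorem \ref{rec}\,(b), a vertex with three legs contributes zero. A vertex with $\Sigma=\{0,1,z_v,\infty\}$ contributes $m_v[z_v]$, where the integer $m_v$ depends only on the vectors $u_x$.

A vertex with three legs has the form $t\mapsto p\,t^u(1-t)^{u'}$. Its legs have vectors $u$, $u'$ and $-u-u'$, and up to torsion their classes $\ell$ are those of $p$. We call it the \emph{tripod} with center $p$ and these vectors.

Let $M_v$ be the variety of all vertices with the same vectors as $\varphi_v$, up to isomorphism. It is $T$ or $T\times M_{0,4}$. The \emph{deformation space} of a network is the closed subscheme $Y\subset\prod_vM_v$ on which all the ratios $\ell_h/\ell_{\bar h}$ keep their given values. The torus $T$ acts freely on $Y$ by translation. We call the network \emph{isolated} if $Y$ has dimension $3$ at the corresponding point.

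A tangent vector $a$ to $\prod M_v$ gives, for each leg $h$, the logarithmic derivative $a_h\in k^3/ku_h$ of $\ell_h$. It is tangent to $Y$ if and only if $a_h=a_{\bar h}$ for all $h$. By Lemma \ref{lag}, $a$ is determined by the $a_h$, and any two tangent vectors $a,a'$ to $\prod M_v$ at the same point satisfy
\begin{align}\label{iso}
\sum_h\det(u_h,a_h,a'_h)=0 .
\end{align}

We shall modify networks by one operation. Let $h$ be a leg with vector $u$, let $w\in N$ be independent of $u$, and let $p\in T(k)$ represent $\ell_h$ up to torsion. To \emph{cross the edge $\{h,\bar h\}$ at $p$ in the direction $w$}, add two tripods $P$ and $P'$ with center $p$ and with vectors
\[
P:\ (-u,\,-w,\,u+w),\qquad P':\ (u,\,w,\,-u-w).
\]
Pair $h$ with the leg $-u$ of $P$, pair $\bar h$ with the leg $u$ of $P'$, and pair the two legs $\pm(u+w)$. The leg $-w$ of $P$ and the leg $w$ of $P'$ remain free.

\subsection{Proof of main result}

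\subsubsection{Networks with a given class}

\begin{prop}\label{exist}
The classes of networks span $B(k)$.
\end{prop}

\begin{proof}
Write $\Lambda=k^\times\otimes\Q$ additively. A leg modulo torsion is a pair $(u,p)$, with $0\neq u\in N$ and $p\in N\otimes\Lambda$ taken modulo $u\otimes\Lambda$. Let $\ml L$ be the abelian group generated by these pairs, with the relations $(u,p)+(-u,p)=0$ and the relations saying that the three legs of a tripod add up to zero.

Set $(0,p)=0$. Then $(u,p)$ is additive in $u$. This is a defining relation for independent vectors, and the case of parallel vectors follows by adding an auxiliary independent vector.

Translation makes $\ml L$ a module over the group ring of $N\otimes\Lambda$. Write $u$ for $(u,0)$. For $a\in\Lambda$, put
\[
X_a=[e_1\otimes a]-1,\qquad Y_a=[e_2\otimes a]-1,\qquad Z_a=[e_3\otimes a]-1
\]
in the group ring. The element $u$ is fixed by $[u\otimes a]$. Taking $u=e_i$, and then $u=e_i+e_j$, we find
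\begin{gather*}
X_ae_1=Y_ae_2=Z_ae_3=0,\\
Y_ae_1=-X_ae_2,\qquad Z_ae_1=-X_ae_3,\qquad Z_ae_2=-Y_ae_3 .
\end{gather*}
Put $\langle a,a'\rangle=X_aY_{a'}e_3$. We have $X_aX_{a'}e_3=-X_aZ_{a'}e_1=0$, and likewise $Y_aY_{a'}e_3=0$. So $\langle\ ,\ \rangle$ is biadditive. Moreover
\[
X_aY_ae_3=-Y_aZ_ae_1=X_aZ_ae_2=-X_aY_ae_3 .
\]
Hence $\langle a,a\rangle=4\langle a/2,a/2\rangle=0$, and $\langle\ ,\ \rangle$ factors through $\bigwedge^2k^\times$.

Now consider Totaro's curve \cite{To}
\[
\varphi_z(t)=(t,\ 1-t,\ 1-z/t).
\]
It is a vertex with $H({\wedge}\varphi_z)=[z]$. Let $a,a'\in\Lambda$ be the classes of $z$ and $1-z$. The sum of its legs at $0$, $1$, $z$ and $\infty$ is
\[
(1+Z_a)(e_1-e_3)+(1+Z_{a'})e_2+(1+X_a)(1+Y_{a'})e_3-(e_1+e_2)=\langle a,a'\rangle .
\]

Any element of $B(k)$ has a positive multiple of the form $\sum_j[z_j]$, with $\sum_j z_j\wedge(1-z_j)=0$. The legs of the $\varphi_{z_j}$ then add up to zero in $\ml L$. The opposites of the legs of a tripod are again the legs of a tripod. So after we add finitely many tripods, each pair $(u,p)$ occurs as often as $(-u,p)$, and the legs can be paired. The connected components of the resulting graph are networks whose classes add up to $\sum_j[z_j]$.
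\end{proof}

Call a network \emph{polarizable} if $b$ lies in the interior of the cone generated by the symmetric matrices $u_h\otimes u_h$. The vectors of such a network span $\Q^3$.

Every network can be made polarizable without changing its class. Indeed, since $b$ is positive definite, it lies in the interior of the cone generated by finitely many matrices $w\otimes w$ with $w\in N$. For each such $w$, cross an edge not parallel to $w$ in the direction $w$, and pair the two free legs with each other.

\subsubsection{Making a network isolated}

\begin{lem}\label{const}
The class of a network is constant on the $k$-points of each irreducible component $Y_0$ of its deformation space.
\end{lem}

\begin{proof}
Give $Y_0$ its reduced structure. The class is $\sum m_v[z_v]$, where the $z_v$ are morphisms $Y_0\to M_{0,4}$. The generic point of $Y_0$ is a network over an extension of $k$. Hence $\sum m_v\,z_v\wedge(1-z_v)=0$ in $\bigwedge^2k(Y_0)^\times$. For any embedding $k\to\C$, the continuous function $\sum m_vD(z_v)$ thus has zero differential on the smooth locus of $Y_0(\C)$, and is constant. Apply Theorem \ref{borel}.
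\end{proof}

Let $h_1,h_2,h_3$ be legs of a network whose vectors $u_1,u_2,u_3$ are independent. Let $c_1,c_2,c_3$ be non-zero integers and put $w=\sum c_iu_i$. The linear form $\eta_i=\det(u_i,w,\,\cdot\,)$ is a character of $T$ which is trivial on $T_{u_i}$ and on $T_w$, and $\sum c_i\eta_i=0$. Define
\begin{align}\label{chi}
\chi=\prod_i\eta_i(\ell_{h_i})^{c_i}:Y\longrightarrow\Gm .
\end{align}
Its logarithmic differential is
\begin{align}\label{lambda}
\lambda(a)=\sum_ic_i\det(u_i,w,a_{h_i})=\sum_{i<j}c_ic_j\det(u_i,u_j,a_{h_i}-a_{h_j}).
\end{align}

\begin{lem}\label{detect}
Suppose that the vectors of a network span $\Q^3$. Let $a$ be a tangent vector to $Y$ which is not an infinitesimal translation. Then $\lambda(a)\ne0$ for some choice of the $h_i$ and $c_i$.
\end{lem}

\begin{proof}
Suppose not. Any two independent vectors $u_h,u_{h'}$ belong to an independent triple. So \eqref{lambda} gives $\det(u_h,u_{h'},a_h-a_{h'})=0$ for all $h,h'$. That is, any two of the lines $a_h+ku_h$ in $k^3$ meet or are parallel.

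Three such lines with independent directions $u_1,u_2,u_3$ have a common point. After subtracting a translation from $a$, we may take this point to be $0$. Then $\det(u_h,u_i,a_h)=0$ for all $h$ and $i=1,2,3$. So $a_h=0$ in $k^3/ku_h$ for all $h$, and $a=0$. This is a contradiction.
\end{proof}

\begin{lem}\label{pin}
Let $y\in Y(k)$ be a point at which $\chi(y)$ is a root of unity and $\lambda$ is non-zero on $T_yY$. Then there is a network $y'$, with deformation space $Y'$, which has the same class as $y$, contains all the vectors of $y$, and satisfies
\[
\dim T_{y'}Y'<\dim T_yY .
\]
\end{lem}

\begin{proof}
We first work modulo torsion, in $N\otimes\Lambda$. Choose $p$ with $\eta_i(p)=\eta_i(\ell_{h_i})$ for $i=1,2$. The same equality then holds for $i=3$, because $\chi(y)$ is torsion and $\sum c_i\eta_i=0$. The kernel of $\eta_i$ is $u_i\otimes\Lambda+w\otimes\Lambda$. So there are points $p_i\in T(k)$ such that, up to torsion, $p_i$ represents $\ell_{h_i}$ and the three $p_i$ agree in $T/T_w$.

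Cross the edge $\{h_i,\bar h_i\}$ at $p_i$ in the direction $w$, and call the new tripods $P_i$ and $P_i'$. Pair the leg $w$ of $P'_i$ with the leg $-w$ of $P_{i+1}$, for $i\in\Z/3$. This is the network $y'$. Only tripods were added, so the class is unchanged.

A tangent vector to $Y'$ at $y'$ consists of a tangent vector $a$ to $\prod M_v$ for the old vertices, and velocities $\dot p_i,\dot p_i'\in k^3$ for the centers of $P_i,P'_i$. The equations are $a_h=a_{\bar h}$ on the edges that were not crossed, and
\begin{gather*}
a_{h_i}\equiv\dot p_i,\quad a_{\bar h_i}\equiv\dot p_i'\pmod{ku_i},\\
\dot p'_i-\dot p_i=\tau_i(u_i+w),\qquad \dot p_{i+1}\equiv\dot p'_i\pmod{kw},
\end{gather*}
for some $\tau_i\in k$. Summing around the cycle gives $\sum\tau_iu_i\in kw$. Hence $\tau_i=\tau c_i$ for a single $\tau\in k$.

Choose $a^0\in T_yY$ with $\lambda(a^0)\neq0$, and apply \eqref{iso} to $a$ and $a^0$. The two legs of an edge that was not crossed cancel. What remains is
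\[
0=\sum_i\det(u_i,\,a_{h_i}-a_{\bar h_i},\,a^0_{h_i})=-\tau\sum_ic_i\det(u_i,w,a^0_{h_i})=-\tau\,\lambda(a^0).
\]
So $\tau=0$. Thus $a\in T_yY$, we have $\dot p'_i=\dot p_i$, and the $\dot p_i$ are congruent modulo $kw$. Therefore
\[
\lambda(a)=\sum_ic_i\det(u_i,w,\dot p_1)=\det(w,w,\dot p_1)=0 .
\]
Finally, suppose $a=0$. Then $\dot p_i\in ku_i$. Since $u_i,u_j,w$ are independent for $i\ne j$, the congruences force all $\dot p_i$ to vanish. So $T_{y'}Y'$ embeds in the kernel of $\lambda$ on $T_yY$.
\end{proof}

\begin{prop}\label{rigid}
The classes of exact, isolated, polarizable networks span $B(k)$.
\end{prop}

\begin{proof}
Let $\beta$ be the class of a network. Among the polarizable networks of class $\beta$, choose one, $y$, for which $\dim T_yY$ is least. We claim that it is isolated.

Otherwise $y$ lies on an irreducible component $Y_0$ of dimension greater than $3$. Apply Lemma \ref{detect} at a smooth point of $Y_{0,\rm red}$. It gives a function $\chi$ as in \eqref{chi} which is not constant on $Y_0$. On a dense open subset of $Y_0$, the form $\lambda$ is non-zero and the tangent space of $Y$ has dimension at most $\dim T_yY$. The image of this subset under $\chi$ is cofinite in $\Gm$, so it contains a root of unity. Take a $k$-point above that root. It is a polarizable network, and its class is $\beta$ by Lemma \ref{const}. Lemma \ref{pin} now contradicts the choice of $y$.

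Next compose all the vertices of $y$ with the $m$-th power map of $T$, where $m$ kills the ratios $\ell_h/\ell_{\bar h}$. The new network is exact and polarizable, and has class $m^3\beta$. It is isolated, because the $m$-th power maps on the $M_v$ and on the $T/T_u$ are \'etale. We conclude by Proposition \ref{exist}.
\end{proof}

\subsubsection{Lifting an isolated network}

By Proposition \ref{rigid}, the next proposition completes the proof of Theorem \ref{main}.

\begin{prop}\label{lift}
The class of an exact, isolated, polarizable network equals $\rho(C,f)$ for some Mumford curve $C$ over $K$ and some morphism $f:C\to A_K$.
\end{prop}

\begin{proof}
We use the notation of Appendix B for the graph $\Gamma$ of the network. The $i$-th coordinates of the vectors $u_h$ form a cycle $\gamma_i\in H_1(\Gamma)$. The cycles $\gamma_1,\gamma_2,\gamma_3$ are independent, since the $u_h$ span $\Q^3$.

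\emph{The equations at $q=0$.} Let $Z\subset S$ be defined by $\pi(\gamma_i,\gamma)=1$ for all $i$ and $\gamma$. At a point of $S$, choose vertices $\varphi_v$ with the given vectors $u_h$. They are unique up to translation. The point lies in $Z$ if and only if the $T$-valued cochain $h\mapsto s_e^{u_h}p_h/p_{\bar h}$ is a coboundary. Equivalently, the $\varphi_v$ can be translated so that
\[
p_{\bar h}=s_e^{u_h}\,p_h\qquad\text{for every edge }e=\{h,\bar h\}.
\]
This defines a morphism $Z\to Y/T$. Its fibers are finite, since $u_h\ne0$. Our network is exact, so it is the image of a point $s\in Z(k)$. It is isolated, so $s$ is an isolated point of $Z$.

\emph{The lengths.} As the network is polarizable, there are positive integers $l_e$ and $c$ with
\[
\sum_el_e\,u_h\otimes u_h=c\,b,\qquad\text{that is,}\qquad\langle\gamma_i,\gamma_j\rangle=c\,b_{ij}.
\]
Multiply the $l_e$ and $c$ by $\det b$. Then there is a homomorphism $\nu:H_1(\Gamma)\to\Z^3$ with $\langle\gamma_i,\gamma\rangle=\sum_jb_{ij}\nu_j(\gamma)$. It satisfies $\nu(\gamma_j)=c\,e_j$.

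\emph{The equations over $k[[q]]$.} Apply Theorem \ref{periods} with these lengths, over $\ml O=\widehat{\ml O}_{S,s}[[q]]$. By \eqref{per}, the element $P(\gamma_i,\gamma)\prod_jQ_{ij}^{-\nu_j(\gamma)}$ is a unit of $\ml O$ congruent to $\pi(\gamma_i,\gamma)$ modulo $q$. In particular it is $1$ at the closed point. Let $F_i(\gamma)\in\ml O$ be its logarithm.

The element $F_i(\gamma)$ is additive in $\gamma$. Also $F_i(\gamma_j)=F_j(\gamma_i)$, because $P$ and $Q$ are symmetric. Complete $\gamma_1,\gamma_2,\gamma_3$ to a basis of $H_1(\Gamma)\otimes\Q$. We see that the ideal $I$ generated by all the $F_i(\gamma)$ has
\[
6+3(g-3)=3g-3
\]
generators. Since $\dim\ml O=3g-2$, we get $\dim\ml O/I\geq1$. On the other hand $\ml O/(I,q)=\widehat{\ml O}_{Z,s}$ is Artinian. So $\ml O/I$ is a finite $k[[q]]$-algebra of dimension one, and there is a local $k[[q]]$-homomorphism $\ml O/I\to R_n$ for some $n$.

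Let $C$ be the resulting Mumford curve. Its periods satisfy $P(\gamma_i,\gamma)=\prod_jQ_{ij}^{\nu_j(\gamma)}$. Hence $(\theta_{\gamma_1},\theta_{\gamma_2},\theta_{\gamma_3})$ descends to an analytic map $C^{\rm an}\to A^{\rm an}$, which is a morphism $f:C\to A$ by GAGA. The special fiber of $C$ is the nodal curve of our network. On the component $v$, the map $\bar f_v$ has the same divisor as $\varphi_v$, so the two differ by a constant. By Theorem \ref{rec}\,(b), $\rho(C,f)=\sum_vH({\wedge}\varphi_v)$.
\end{proof}

\section{The generic abelian threefold}

Let $F$ be the union over $n\ge3$ of the function fields of the moduli spaces $\ml A_{3,n}$ over $\Q(\mu_n)$, which classify principally polarized abelian threefolds with full level $n$ structure. Let $A$ be the universal threefold over $F$. We treat at the same time the case where $F$ is the corresponding union of function fields of modular curves, and $A$ is the cube of the universal elliptic curve.

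\begin{lem}\label{generic}
There are a matrix $Q$ as in \eqref{per}, with entries in $\Q((q))$, and an embedding $F\subset L:=\bigcup_n\Q^{\rm ab}((q^{1/n}))$ such that $A_L\simeq A_{Q,L}$.
\end{lem}

\begin{proof}
If $Q$ has entries in $\Q((q))$, all torsion points of $A_Q$ are $L$-rational. So it is enough to choose $Q$ with generic moduli point. For the cube of an elliptic curve, take the Tate curve, whose $j$-invariant is transcendental.

In the other case, put $Q_{ij}=q^{b_{ij}}(1+y_{ij})$, with $(y_{ij})$ in the open unit polydisc of dimension $6$. The map from this polydisc to the moduli space $\ml A_3$ is analytic. Its fibers are countable, since the polarized variety $A_Q$ determines $Q$ up to $\mathrm{GL}_3(\Z)$. As $\dim\ml A_3=6$, the preimage of a proper closed subvariety is a proper analytic subset. It meets $(q\Q[[q]])^6$ in a nowhere dense set. There are only countably many subvarieties defined over $\Q$, so Baire's theorem gives the required $Q$.
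\end{proof}

For $d\geq1$, let $\Gr_d\subset\Gr(A_{\bar F})$ be the span of the classes whose $\Gal(\bar F/F)$-orbit has at most $d$ elements.

\begin{thm}\label{degree}
For every $d$, the space $\Gr(A_{\bar F})/\Gr_d$ is infinite-dimensional.
\end{thm}

\begin{proof}
Extend the embedding of Lemma \ref{generic} to $\bar F\subset K$. Griffiths groups do not change under extensions of algebraically closed fields. So Theorem \ref{mth} gives a surjection $\rho:\Gr(A_{\bar F})\to B(k)$.

An element $\sigma\in\Gal(\Qb/\Q^{\rm ab})$ acts on $K$, fixes $F$ and preserves $\bar F$. Its power $\sigma^{d!}$ fixes $\Gr_d$, and hence fixes $\rho(\Gr_d)$.

Take $n\ge5$ so large that the exponent of the alternating group $\mathfrak A_n$ does not divide $d!$. Let $E/\Q(i)$ be a Galois extension with group $\mathfrak A_n$. Since $\mathfrak A_n$ is simple and non-abelian, $\Gal(\Qb/\Q^{\rm ab})$ maps onto it, and the images of the $\sigma^{d!}$ generate it. By Theorem \ref{borel}, $B(E)\subset B(k)$ is the regular representation of $\mathfrak A_n$. So $B(E)\cap\rho(\Gr_d)$ has dimension at most one. Hence $\Gr(A_{\bar F})/\Gr_d$ has dimension at least $n!/2-1$, for all large $n$.
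\end{proof}

A Hecke correspondence gives an automorphism $\tau$ of $F$ and an isogeny $A^\tau\to A$ over $F$. Each extension of $\tau$ to $\bar F$ then acts on $\Gr(A_{\bar F})$. The images of a class under these operators are its \emph{Hecke translates}.

\begin{cor}[Corollary \ref{mcor}]\label{hecke}
The Ceresa cycles of the Jacobians isogenous to $A_{\bar F}$ span a subspace of infinite codimension in $\Gr(A_{\bar F})$. So do the Hecke translates of any finite set of classes.
\end{cor}

\begin{proof}
All torsion points and endomorphisms of $A$ are defined over $F$. So a Jacobian $J$ isogenous to $A_{\bar F}$ is defined over $F$, together with its polarization and its isogenies to $A$. By Torelli's theorem, $\Gal(\bar F/F)$ preserves the curve in $J$ up to translation and sign. It therefore preserves the Ceresa class up to sign, and the image of this class lies in $\Gr_2$.

A finite set of classes lies in some $\Gr_d$. The Hecke operators normalize the action of $\Gal(\bar F/F)$, so they preserve $\Gr_d$. Both assertions now follow from Theorem \ref{degree}.
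\end{proof}

\appendix

\section{Deformations of a vertex}

We prove the two facts about tangent vectors used in Section 3.

\begin{lem}\label{lag}
Let $\varphi:\PP^1\setminus\Sigma\to T$ be a vertex. For a first-order deformation $a$ of $\varphi$ with fixed vectors $u_x$, let $a_x\in k^3/ku_x$ be the logarithmic derivative of $\ell_x$.
\begin{enumerate}[{\rm (1)}]
\item Any two deformations $a,a'$ satisfy $\sum_{x\in\Sigma}\det(u_x,a_x,a'_x)=0$.
\item If all $a_x$ vanish, then $a=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a coordinate $t$ with $\infty\notin\Sigma$, so that $\varphi=p\prod_x(t-x)^{u_x}$. The deformation is given by the logarithmic derivative $\dot p\in k^3$ and the velocities $\dot x$. Put
\[
\vartheta=\sum_x\frac{u_x}{t-x},\qquad \xi=\dot p-\sum_x\frac{\dot x\,u_x}{t-x}.
\]
We have $p_x=p\prod_{y\neq x}(x-y)^{u_y}$. Differentiating, we see that $\xi+\dot x\vartheta$ is regular at $x$, and that its value there represents $a_x$.

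(1) Consider the form $\det(\vartheta,\xi,\xi')\,dt$. It is unchanged when we add multiples of $\vartheta$ to $\xi$ and $\xi'$. So it has at most a simple pole at $x$, with residue $\det(u_x,a_x,a_x')$. It is regular at infinity, because $\sum u_x=0$ gives $\vartheta=O(t^{-2})$. The residue theorem gives the assertion.

(2) We may keep three points of $\Sigma$ fixed. If $|\Sigma|=3$, then $\dot p\in\bigcap_xku_x=0$. Otherwise let $z$ be the fourth point. For the three points $x\ne z$ we have
\[
\dot p-\frac{\dot z\,u_z}{x-z}\in ku_x .
\]
Any three of the four vectors are independent. It follows that $\dot p=cu_z$ for some $c\in k$, and that $c=\dot z/(x-z)$ for three different values of $x$. Hence $\dot z=c=0$.
\end{proof}

\section{Periods of Mumford curves}

Let $\Gamma$ be a connected graph with first Betti number $g$, whose vertices $v$ have valence $n_v\geq3$. We regard $\gamma\in H_1(\Gamma)=H_1(\Gamma,\Z)$ as an integer-valued function on half-edges, with $\gamma_{\bar h}=-\gamma_h$ and with sum zero at each vertex. Put
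\[
S=\prod_vM_{0,n_v}\times\prod_e\Gm ,
\]
with coordinate $s_e$ on the factor of the edge $e$. This is a smooth variety of dimension $3g-3$.

Over $S$ we have projective lines $C_v$ with marked points $x_h$. Choose local parameters $t_h$ at these points. Let $f_{\gamma,v}$ be a function on $C_v$ with divisor $\sum_h\gamma_h[x_h]$, and let $c_h(\gamma)\,t_h^{\gamma_h}$ be its leading term at $x_h$. For positive integers $l_e$, put
\[
\langle\gamma,\gamma'\rangle=\sum_{e=\{h,\bar h\}}l_e\gamma_h\gamma'_h,\qquad
\pi(\gamma,\gamma')=\prod_{e=\{h,\bar h\}}\Bigl(s_e^{\gamma_h}\,\frac{c_h(\gamma)}{c_{\bar h}(\gamma)}\Bigr)^{\gamma'_h}.
\]
The unit $\pi(\gamma,\gamma')$ on $S$ does not depend on the choice of the $f_{\gamma,v}$.

Fix $s\in S(k)$ and put $\ml O=\widehat{\ml O}_{S,s}[[q]]$. Over $\ml O/q$, glue the $C_v$ along the edges of $\Gamma$. Stable curves are unobstructed and their nodes can be smoothed independently. So this curve extends to a stable curve $\ml C$ over $\ml O$, with local equations $t_ht_{\bar h}=s_eq^{l_e}$ for suitable lifts of the parameters. We use the uniformization of its Jacobian in the following form.

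\begin{thm}[Mumford \cite{Mu1}, Manin--Drinfeld \cite{MD}; see also {\cite[III.8]{FC}, \cite[\S3]{Ic}}]\label{periods}
There is a symmetric bimultiplicative pairing $P:H_1(\Gamma)\times H_1(\Gamma)\to\ml O[1/q]^\times$ with the following properties.
\begin{enumerate}[{\rm (1)}]
\item Let $\ml O\to R_n$ be a local $k[[q]]$-homomorphism, and let $C$ be the generic fiber of the induced curve. On the universal covering of $C^{\rm an}$ there are invertible functions $\theta_\gamma$, for $\gamma\in H_1(\Gamma)$. A deck transformation of class $\gamma'$ multiplies $\theta_\gamma$ by $P(\gamma,\gamma')$. After scaling, the reduction of $\theta_\gamma$ on any lift of $C_v$ has divisor $\sum_h\gamma_h[x_h]$.
\item The element $q^{-\langle\gamma,\gamma'\rangle}P(\gamma,\gamma')$ is a unit of $\ml O$, congruent to $\pi(\gamma,\gamma')$ modulo $q$.
\end{enumerate}
\end{thm}

Here $P$ is the period pairing of the semiabelian scheme $\mathrm{Pic}^0_{\ml C/\ml O}$, and the $\theta_\gamma$ are the automorphic functions of Manin and Drinfeld. Let us check the leading term in (2). The description in (1) is also valid over the completion of $\ml O$ at the prime $(q)$. Suppose that $\theta_\gamma$ has leading term $\mu_vf_{\gamma,v}$ on a lift of $C_v$. Let $e=\{h,\bar h\}$ join $v$ to $v'$. On the annulus of $e$, the leading term of $\theta_\gamma$ is
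\[
\mu_v\,c_h(\gamma)\,t_h^{\gamma_h}=\mu_v\,c_h(\gamma)\,(s_eq^{l_e})^{\gamma_h}\,t_{\bar h}^{\gamma_{\bar h}} .
\]
So $\mu_{v'}/\mu_v$ has leading term $(s_eq^{l_e})^{\gamma_h}c_h(\gamma)/c_{\bar h}(\gamma)$. Multiplying these ratios along $\gamma'$ gives (2).

\end{document}
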